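\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Space-time Gaussian free fields in last passage percolation and interlacing growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two limit theorems for time-like correlations, which lie outside the reach of determinantal formulas. First, we condition Brownian last passage percolation in a long rectangle on a lower tail event. Inside an explicit liquid region the passage times then converge, without normalisation, to a Gaussian free field. This extends to geometric and other i.i.d.\ weights in thin rectangles. Second, we prove the Brownian case of the Borodin--Ferrari conjecture for averaged heights: Warren's interlacing growth process converges to a single Gaussian free field, jointly in all space-time directions. Both proofs combine monotonicity with integration by parts.
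\end{abstract}

\maketitle

\section{Introduction and main results}

Let $B_1,B_2,\dots$ be independent standard Brownian motions. The Brownian last passage time is
\begin{equation}
L(t,j)=\max_{0=t_0\le t_1\le\dots\le t_j=t}\ \sum_{i=1}^j\big(B_i(t_i)-B_i(t_{i-1})\big).
\end{equation}
This is the diffusive limit of the geometric last passage percolation (LPP) model of \cite{Joh00}. The variable $L(n,N)$ is distributed as the largest eigenvalue of a GUE matrix \cite{Bar01}. It is therefore close to $2\sqrt{nN}$, with Tracy--Widom fluctuations.

For geometric weights, Byun, Charlier, Moreillon and Simm \cite{BCMS} computed the lower tail probability up to and including the constant term, by means of a duality with the Jacobi ensemble. Their result gives the cost of the rare event. We ask what the passage times look like when it occurs. For exclusion processes conditioned on a large current, physical arguments predict that Kardar--Parisi--Zhang fluctuations give way to a free boson \cite{KS17}.

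The difficulty depends on the relative position of the points $(t,j)$ and $(t',j')$.
\begin{itemize}
\item \textbf{Space-like pairs}, with $(t'-t)(j'-j)\le0$. The joint law is a marginal of a determinantal process.
\smallskip
\item \textbf{Time-like pairs}, with $(t'-t)(j'-j)>0$. No such description is available, yet every two-dimensional average involves these pairs.
\end{itemize}
The same obstacle is the subject of a conjecture of Borodin and Ferrari on growth in $2+1$ dimensions. We overcome it in both settings.

Throughout, $\phi$ is the Gaussian free field on the upper half-plane $\HH$, with covariance
\[
\g(w,w')=\frac12\log\Big|\frac{w-\overline{w'}}{w-w'}\Big|.
\]
Put $h(w)=\pi-\arg w+\re w\,\im w/|w|^2$. By Proposition~\ref{Prop_shape} below, the equations
\begin{equation}\label{def of w}
1-y=\frac{h(w)}{h(1+w)},\qquad t=\frac1{|w|^2}-\frac{1-y}{|1+w|^2}
\end{equation}
define a homeomorphism $(t,y)\mapsto w(t,y)$ onto $\HH$ from the \emph{liquid region}
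\[
\mathcal L=\big\{(t,y):\ t>0,\ 0<y<1,\ t^{1/3}+(1-y)^{1/3}>1\big\}.
\]

\begin{thm}[\textbf{Fluctuations in the lower tail}]\label{Thm_LPP}
Let $n/N^2\to\infty$, and condition on $\mathcal E=\{L(n,N)\le -n\}$. Write $w=w(t,y)$ and $L_N(t,y)=L(tN,\lceil yN\rceil)$.
\begin{itemize}
\item[(a)] \textup{\textbf{(Limit shape)}} For $(t,y)\in\mathcal L$, in probability as $N\to\infty$,
\[
\frac{L_N(t,y)}N\to-\frac1w+\frac{1-y}{1+w}-t(1+w).
\]
\item[(b)] \textup{\textbf{(Free field)}} For $F\in C_c^\infty(\mathcal L)$, in distribution as $N\to\infty$,
\[
\iint F(t,y)\,\im w\,\big(L_N(t,y)-\E[L_N(t,y)\,|\,\mathcal E]\big)\,dt\,dy\to\iint F(t,y)\,\phi(w)\,dt\,dy .
\]
The same holds jointly for the integrals in $t$ along finitely many rows $y$.
\end{itemize}
\end{thm}

By Brownian scaling, the slope $-1$ in $\mathcal E$ may be replaced by any negative slope. The result does not depend on the weights being Gaussian.

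\begin{cor}[\textbf{General weights}]\label{Cor_general}
Let $G_{i,j}$ be the lattice passage times for i.i.d.\ weights with mean $0$, variance $1$ and $\E e^{c|\omega|}<\infty$ for some $c>0$, for instance normalised geometric weights. Fix $\alpha\in(\frac13,\frac12)$ and $0<\gamma<\min(\alpha-\frac13,\frac12-\alpha)$. Let $b=n^{-\alpha}$ and $N=\lfloor n^\gamma\rfloor$, and condition on $G_{n,N}\le-bn$. Then Theorem~\ref{Thm_LPP} holds for $b\,G_{\lfloor tN/b^2\rfloor,\lceil yN\rceil}$ in place of $L_N(t,y)$, with the deterministic centring of the Brownian model of length $nb^2$.
\end{cor}

Next, we turn to the growth process of which $L$ is the edge. Warren's process \cite{War07} is an array $(X^n_r(t))_{1\le r\le n}$ started at $0$. Each $X^n_r$ is driven by its own Brownian motion, and is reflected upwards from $X^{n-1}_r$ and downwards from $X^{n-1}_{r-1}$. The top particles $X_1^n(t)$ are the passage times $L(t,n)$, and the whole array is the diffusive limit of the Borodin--Ferrari dynamics \cite{GS15}.

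Borodin and Ferrari proved that their height function converges to the free field along space-like paths. They conjectured that the space-like assumption can be dropped \cite[Conjecture 1.4]{BF14}. With $T_p$ the Chebyshev polynomials, set
\[
\mathcal X_p(t,n)=\sum_{r=1}^n2T_p\Big(\frac{X^n_r(t)}{2\sqrt{nt}}\Big)-\E\sum_{r=1}^n2T_p\Big(\frac{X^n_r(t)}{2\sqrt{nt}}\Big).
\]
These are the Fourier modes of the centred height function $x\mapsto\#\{r:X^n_r(t)\ge x\}$.

\begin{thm}[\textbf{Borodin--Ferrari conjecture, Brownian case}]\label{Thm_Warren}
As $N\to\infty$, jointly for any finite set of triples $(p,t,\nu)$ with $p\ge1$ and $t,\nu>0$,
\[
\mathcal X_p(tN,\lfloor\nu N\rfloor)\to\frac{2p}\pi\int_0^\pi\phi\big(\sqrt{\nu/t}\,e^{i\vartheta}\big)\sin(p\vartheta)\,d\vartheta
\]
in distribution. Moreover, if $\nu/t=\nu'/t'$, then $\mathcal X_p(tN,\lfloor\nu N\rfloor)-\mathcal X_p(t'N,\lfloor\nu'N\rfloor)\to0$ in $L^2$.
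\end{thm}

\begin{rem}[Comparison with matrix dynamics]
The corners of Hermitian Brownian motion have the same space-like laws as Warren's process, but a different time-like limit. For $t<t'$ and $n<n'$, their traces have covariance $nt$. Theorem~\ref{Thm_Warren} gives the larger value $\min(nt',n't)$ to leading order.
\end{rem}

\begin{rem}[What is not proved]
The duality in Theorem~\ref{Thm_duality} holds for every rectangle, but our asymptotic analysis needs $n\gg N^2$. We do not treat the regime $n\asymp N$ of \cite{BCMS}, and we make no claim outside $\mathcal L$. Theorem~\ref{Thm_Warren} concerns Brownian dynamics and averaged heights. It does not settle the original conjecture, which concerns pointwise moments in the lattice model.
\end{rem}

We briefly review related work. Functional large deviation bounds in the lower tail were obtained in \cite{OT19}, and geodesics were shown to delocalise in \cite{BGS19}. Conditioned geometric LPP is a five-vertex model. Its limit shapes, its conformal coordinate and its variable stiffness, which correspond to $w$ and $\im w$ above, were studied in \cite{dGKW,KP22}. Free field convergence for the six-vertex model with $-1\le\Delta\le-\frac12$ was recently proved in \cite{DKLM} by different methods. Time-like correlations of the type in Theorem~\ref{Thm_Warren} were computed in \cite{BCF18} for a Gaussian degeneration of the dynamics.

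Both proofs rest on one observation. By monotonicity, the conditional expectations that carry information in time-like directions are Lipschitz in the supremum norm. Their covariance with a linear statistic can then be found by integration by parts, provided that the displacement of \emph{every} relevant particle is known to leading order.

Several of our tools are borrowed. Integration by parts for linear statistics is used as in \cite{LLW19}, and monotone couplings as in \cite{CH14}. The linearised Dyson dynamics comes from \cite{BEYY16}, the observable \eqref{Ito} from \cite{Bou22}, and the use of characteristics from \cite{HL19}.

\subsection*{Outlook of the paper}
\begin{itemize}
\item In Section~\ref{Sec_duality}, we identify each row of the conditioned model with one eigenvalue of a random matrix, and we compute the limit shape.
\item In Section~\ref{Sec_DBM}, we estimate the response of a single bulk eigenvalue to a perturbation.
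\item In Section~\ref{Sec_LPP}, we join the rows and prove Theorem~\ref{Thm_LPP} and Corollary~\ref{Cor_general}.
\item In Section~\ref{Sec_Warren}, which can be read on its own, we prove Theorem~\ref{Thm_Warren}.
\end{itemize}

From now on all Brownian motions have variance $t/N$, and Hermitian Brownian motion $H(t)$ has density proportional to $e^{-N\tr H^2/2t}$. Eigenvalues are listed in decreasing order. We write $\Delta(x)=\prod_{q<q'}|x_q-x_{q'}|$ and $\avg_q=\frac1N\sum_q$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$.

\section{Duality and the limit shape}\label{Sec_duality}

\subsection{A matrix model for the conditioned rows}
Put $G(t,j)=N^{-1}L(tN,j)$ and $T=n/N$, so that $\mathcal E=\{G(T,N)\le-T\}$.

\begin{thm}[\textbf{Duality}]\label{Thm_duality}
Let $T>0$, $\ell\in\R$ and $1\le k_*\le k<N$. Condition $H$ on $H(T)\le\ell$. Let $Y=(\ell-H(T))^{1/2}O$, where $O$ is an independent Haar unitary matrix, and let $Y_k$ consist of the first $k$ columns of $Y$. Let $\lambda(t)$ be the spectrum of $H(t)+Y_kY_k^*$.

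There is a function $\zeta$ of $B_{N-k_*+1},\dots,B_N$, which does not depend on $k$, such that, conditionally on $G(T,N)\le\ell$,
\[
\big(G(\cdot,N-k),\,\zeta\big)\overset{d}{=}\big(\lambda_{k+1}(\cdot),\,\operatorname{spec}Y_{k_*}^*Y_{k_*}\big).
\]
Moreover, $\lambda$ is a Markov process, and $\operatorname{spec}Y_{k_*}^*Y_{k_*}$ is independent of it given $\lambda(0)$.
\end{thm}

\begin{proof}
We use the Brownian Robinson--Schensted transformation \cite{OY02,OC03}. It maps the first $p$ of a sequence of independent Brownian motions to a Dyson Brownian motion $\Lambda^p$ started at $0$. The top particle $\Lambda_1^p$ is the passage time through these $p$ rows. Given the path $\Lambda^p$ on $[0,T]$, the array $(\Lambda^{p'}(T))_{p'\le p}$ is a uniform Gelfand--Tsetlin pattern with top row $\Lambda^p(T)$. By \cite{Bar01}, it is then distributed as the spectra of the corners of a unitarily invariant matrix with that spectrum.

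Let $j=N-k$. Build $\Lambda$ from $B_1,\dots,B_j$, and $\widehat\Lambda$ from the time reversals of $B_N,\dots,B_{j+1}$. Then
\[
G(T,N)=\max_t\big(\Lambda^j_1(t)+\widehat\Lambda^k_1(T-t)\big).
\]
So the conditioning says that the $k$ paths $\ell-\widehat\Lambda^k(T-\cdot)$ stay above the $j$ paths $\Lambda^j$. Call these $N$ paths $\lambda$, and put $\zeta=\ell-\widehat\Lambda^{k_*}(T)$. Then $\lambda_{k+1}=G(\cdot,j)$. Given $\lambda$, the vector $\zeta$ is the spectrum of a corner of an invariant matrix with spectrum $(\lambda_q(0))_{q\le k}$. The same holds in the matrix model, by right unitary invariance of $Y_k$. It remains to identify the law of $\lambda$.

Start $\Lambda^j$ and $\widehat\Lambda^k$ from vectors $\ep$ and $\ep'$ with distinct small entries. Write $a=(\mu,\ep)$ for $\lambda(0)$ and $d=(\ell-\ep',\ell-\nu)$ for $\lambda(T)$. Dyson Brownian motion is the Doob transform by $\Delta$ of Brownian motion killed at collisions. Hence, given $(a,d)$, the conditioned paths are non-intersecting bridges. The density of $(\mu,\nu)$ is proportional to $\Delta(\mu)\Delta(\nu)\det[e^{-N(a_q-d_{q'})^2/2T}]$.

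By the Harish-Chandra--Itzykson--Zuber formula, the same law arises as follows. Take independently rotated matrices $A,D$ with spectra $a,d$ and weight $\Delta(\mu)\Delta(a)\Delta(\nu)\Delta(d)$. Tilt by $e^{-N\tr(D-A)^2/2T}$, and take the spectrum of a Hermitian Brownian bridge from $A$ to $D$.

As $\ep,\ep'\to0$, the normalised weight tends to $\Delta(\mu)^2\prod\mu_q^j\,\Delta(\nu)^2\prod\nu_q^k$. This corresponds to $A=Y_kY_k^*$ and $D=\ell-YY^*+Y_kY_k^*$ with $Y$ distributed by Lebesgue measure. After the tilt, $\ell-YY^*$ is a GUE matrix conditioned to be at most $\ell$. The limit is justified by dominated convergence, and on the LPP side by the fact that $G(T,N)$ has no atoms. The Markov property follows from the description by bridges.
\end{proof}

Let $\mathbb Q$ be the law under which $Y$ has independent complex Gaussian entries of variance $1/N$, and $H'$ is an independent Hermitian Brownian motion.

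\begin{prop}[\textbf{Long rectangles}]\label{Prop_density}
Let $\ell=-T$ and $T/N\to\infty$, and fix $T_1$. The density of $(Y,(H(t)+t)_{t\le T_1})$ with respect to the $\mathbb Q$-law of $(Y,H')$ tends to $1$ in $L^p(\mathbb Q)$, for every $p<\infty$.
\end{prop}

\begin{proof}
Expanding the Gaussian weights shows that the density is proportional to $e^{-NS/2(T-T_1)}$, where $S=\tr(YY^*+H'(T_1))^2\ge0$. The convex event $\{\|Y\|,\|H'(T_1)\|\le C\}$ has probability at least $1-e^{-cN}$. On it, $S$ is an $O(1)$-Lipschitz function of standard Gaussian variables. Let $\bar S=O(N)$ be the mean of a Lipschitz extension.

If $\ep_N\downarrow0$, Gaussian concentration gives $\E e^{-\ep_N(S-\bar S)}\to1$, since the bad event contributes at most $e^{o(N)-cN}$. So every positive moment of the density tends to $1$.
\end{proof}

It therefore suffices to study the spectrum $\lambda(t)$ of $Y_kY_k^*+H'(t)$ under $\mathbb Q$. The row $G(t,N-k)$ corresponds to $\lambda_{k+1}(t)-t$.

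\subsection{The limit shape}
For $\kappa\in(0,1)$ and $w\in\HH$, define
\begin{gather*}
x_t(w)=-\frac1w+\frac\kappa{1+w}-tw,\qquad \tau(w)=\frac1{|w|^2}-\frac\kappa{|1+w|^2},\\
\mathsf n(w)=\kappa+\frac{h(w)-\kappa h(1+w)}\pi,\qquad u=\frac w{1+w}.
\end{gather*}
Then $\im x_t(w)=(\tau(w)-t)\im w$. Let $D_t=\{w\in\HH:\tau(w)>t\}$, so that $D_0=\{\kappa|u|^2<1\}$. Put $t_\kappa=(1-\kappa^{1/3})^3$.

\begin{prop}\label{Prop_shape}
Let $t\ge0$.
\begin{itemize}
\item[(a)] The map $x_t:D_t\to\HH$ is conformal. Its inverse is $m_t(z)=\int\rho_t(dx)/(x-z)$ for a compactly supported probability measure $\rho_t$. The measure $\rho_0$ is the Marchenko--Pastur law, with mass $1-\kappa$ at $0$.
\item[(b)] The points where $\rho_t$ has positive density are the points $x=x_t(w)$ with $w\in\HH$ and $\tau(w)=t$. At such a point $x_t'(w)\ne0$, the density is $\im w/\pi$, and $\rho_t([x,\infty))=\mathsf n(w)$.
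\item[(c)] At these points $\mathsf n$ takes every value in $(0,\kappa)$. It takes the value $\kappa$ if and only if $t>t_\kappa$.
\item[(d)] The equations \eqref{def of w} define a homeomorphism between $\HH$ and $\mathcal L$.
\end{itemize}
\end{prop}

\begin{proof}
(a) For $z\in\HH$, the equation $x_t(w)=z$ has no real root, and it has exactly one root in $\HH$ when $z\to i\infty$. So it always has exactly one. This root is a Pick function, analytic at infinity and asymptotic to $-1/z$.

(b) A non-real root of a real polynomial of degree at most $3$ is simple. Integrating $-w\,dx_t(w)$ gives
\[
\int\log(x_t(w)-x)\rho_t(dx)=-\log(-w)+\kappa\Big(\log(1+w)+\frac1{1+w}-1\Big)+\frac{tw^2}2 .
\]
Now take imaginary parts.

(c) For $t>0$, the function $m_t$ extends continuously to $\R$. Where $w=m_t(x)$ is real, the last formula shows that $\rho_t([x,\infty))$ is $0$, $\kappa$ or $1$. The value $\kappa$ occurs only if $w<-1$, and then $\tau(w)\ge t$. Since $\max_{w<-1}\tau(w)=t_\kappa$, the stated values are attained at points of positive density. The case $t=0$ is explicit.

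If $t<t_\kappa$, the real points $w<-1$ with $\tau(w)>t$ give a gap in the support with mass $\kappa$ to its right, so $\kappa$ is not attained. By (b), the map $w\mapsto(\tau,\mathsf n)$ is locally invertible. The set of attained pairs is thus open, which excludes $t=t_\kappa$.

(d) Let $\alpha_0=\pi-\arg w$ and $\alpha_1=\pi-\arg(1+w)$, so that $\alpha_0<\alpha_1$. Let $\mathsf h(\alpha)=\alpha-\sin\alpha\cos\alpha$, which is increasing. Then $\kappa:=h(w)/h(1+w)=\mathsf h(\alpha_0)/\mathsf h(\alpha_1)$ lies in $(0,1)$. For this $\kappa$ we have $\mathsf n(w)=\kappa$, and
\[
(\im w)^2\tau(w)=\sin^2\alpha_0-\kappa\sin^2\alpha_1>0.
\]
Indeed, $\sin^2\alpha/\mathsf h(\alpha)$ is decreasing, since its derivative has the sign of $\alpha\cos\alpha-\sin\alpha$. By (b) and (c), the map $w\mapsto(\tau(w),1-\kappa)$ is a continuous bijection onto $\mathcal L$. It is a homeomorphism by invariance of domain.
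\end{proof}

The row $y=1-\kappa$ is mapped to the analytic arc $\Gamma_\kappa=\{\mathsf n=\kappa\}$. The later rows fill the connected open set $U_\kappa=\{\mathsf n<\kappa\}$, which contains $\HH\setminus D_0$.

\subsection{The initial data}
Let $\kappa=k/N$ stay in a compact subset of $(0,1)$. The nonzero eigenvalues $\mu_1,\dots,\mu_k$ at time $0$ have density proportional to $\Delta(\mu)^2\prod\mu_q^{N-k}e^{-N\mu_q}$. Define
\[
e_p(x)=2\kappa^{p/2}T_p\Big(\frac{1+\kappa-x}{2\sqrt\kappa}\Big),\qquad\xi_p(k)=\sum_qe_p(\mu_q)-\E\sum_qe_p(\mu_q).
\]
We use three known facts.
\begin{itemize}
\item[(W1)] For every $\ep>0$, w.o.p.\ $\sup_x|\#\{q:\lambda_q(0)\ge x\}-N\rho_0([x,\infty))|\le N^\ep$, and every $\mu_q$ is within $o(1)$ of the continuous part of $\rho_0$ \cite[Theorems 3.1 and 3.3]{PY14}.
\item[(W2)] $\operatorname{Var}F(\mu)\le\frac2N\E\sum_q\mu_q(\partial_qF)^2$. This is the Gaussian Poincar\'e inequality.
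\item[(W3)] The $\xi_p(k)$ are jointly asymptotically Gaussian, with $\Cov(\xi_p(k),\xi_{p'}(k'))\to\delta_{pp'}\,p\min(\kappa,\kappa')^p$. This is \cite[Proposition 1.2]{DP18} in the Chebyshev basis. All joint moments converge, by hypercontractivity.
\end{itemize}

\section{The response of a bulk eigenvalue}\label{Sec_DBM}

In this section we work under $\mathbb Q$, with $\kappa=k/N$ and $T_1$ fixed. The spectrum solves
\[
d\lambda_q=N^{-1/2}d\beta_q+\avg_{q'\ne q}\frac{dt}{\lambda_q-\lambda_{q'}},
\]
where the $\beta_q$ are standard Brownian motions. Let $\mathcal F_t$ be its filtration. The derivative $U(t,s)$ of $\lambda(s)$ with respect to $\lambda(t)$ is the solution operator of $\dot v=\mathcal Av$, where
\[
(\mathcal Av)_q=\avg_{q'\ne q}\frac{v_{q'}-v_q}{(\lambda_{q'}-\lambda_q)^2}.
\]
It is a doubly stochastic matrix. To define $U(0,s)$, start the zero eigenvalues at distinct points of $[-e^{-N},0]$. By the maximum principle this moves $\lambda$ by at most $e^{-N}$, which affects nothing below.

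Fix $w\in\HH$, and write $\theta=\im w$, $z_t=x_t(w)$ and $\eta_t=\im z_t$. Then $\dot z_t=-w$ and $\dot\eta_t=-\theta$. Let $m_N=\avg_q(\lambda_q-z_t)^{-1}$. If $\Phi$ is adapted and $\dot\Phi=\mathcal A\Phi-\mathcal D$, then It\^o's formula and the symmetry of $\mathcal A$ give
\begin{equation}\label{Ito}
d\avg_q\frac{\Phi_q}{\lambda_q-z_t}=\avg_q\Big(\frac{(m_N-w)\Phi_q}{(\lambda_q-z_t)^2}-\frac{\mathcal D_q}{\lambda_q-z_t}\Big)dt-\frac1{N^{3/2}}\sum_q\frac{\Phi_q\,d\beta_q}{(\lambda_q-z_t)^2}.
\end{equation}

Fix a compact set $\mathcal C\subset\HH$. Call $(s,q)$ a \emph{bulk point} if $s\le T_1$ and some $w=w(s,q)\in\mathcal C$ satisfies $\tau(w)=s$ and $\mathsf n(w)=(q-1)/N$.

\begin{lem}\label{Lem_local}
Fix $\delta,\ep>0$. W.o.p., $|m_N-w|\le N^\ep/(N\eta_t)$ for all $t\le T_1$ and all $w$ with $|w|\le N$, $\theta\ge1/N$ and $N\theta\eta_t\ge N^\delta$. Moreover, w.o.p.\ $|\lambda_q(s)-x_s(w(s,q))|\le N^{-c}$ at all bulk points, for some $c>0$.
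\end{lem}

\begin{proof}
Let $2\ep<\delta$, and take $\Phi=1$ in \eqref{Ito}. At time $0$ the bound follows from (W1). Stop when $|m_N-w|$ reaches $N^{2\ep}/(N\eta_t)$. Until then,
\[
\avg_q|\lambda_q-z_t|^{-2}=\frac{\im m_N}{\eta_t}\le\frac{\theta(1+N^{2\ep-\delta})}{\eta_t}.
\]
So the martingale term has bracket $O((N\eta_t)^{-2})$, and it is at most $N^\ep/(N\eta_t)$ w.o.p. Gronwall's inequality gives $|m_N-w|\le CN^\ep\log N/(N\eta_t)$, so the stopping does not occur. A union bound over a polynomial net makes this uniform in $w$.

Taking $\eta_t=N^{-1/10}$ shows that the empirical measure is within L\'evy distance $N^{-c}$ of $\rho_t$. The last claim follows, since the density is bounded below near bulk points.
\end{proof}

Let $E_t(w,x)=\im\,(x-x_t(w))^{-1}$ for $w\in D_t$, and $E_t(w,x)=0$ otherwise.

\begin{lem}\label{Lem_response}
There is $c>0$ with the following property. Let $\delta>0$ and $t_0\in[0,T_1]$, and let $v$ be $\mathcal F_{t_0}$-measurable with $|v_q|\le1$. W.o.p., the following hold at all bulk points $(s,q)$ with $s>t_0$, where $w=w(s,q)$.
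\begin{itemize}
\item[(a)] $U(t_0,s)_{qq'}\le N^{\delta-1}/(s-t_0)$ for all $q'$.
\item[(b)] If $s-t_0\ge N^{-c}$, then $(U(t_0,s)v)_q=\theta^{-1}\avg_{q'}v_{q'}E_{t_0}(w,\lambda_{q'}(t_0))+O(N^{-c})$.
\item[(c)] If $t_0=0$ and $v=\psi(\lambda(0))$ with $\psi$ Lipschitz, then $(U(0,s)v)_q=\psi(\re x_0(w))+O(\sqrt s+N^{-c})$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\eta_*=N^{\delta-1}$ and take $\ep<\delta/8$. For $\tilde w$ near $\mathcal C$, follow $z_t=x_t(\tilde w)$ from time $t_0$ for as long as $\eta_t\ge\eta_*$. Let $\pi_q=\im\,(\lambda_q-z_t)^{-1}$. If $\Phi\ge0$, then \eqref{Ito} and Lemma~\ref{Lem_local} show that $M=\avg_q\Phi_q\pi_q$ satisfies
\begin{equation}\label{mult}
dM=M(b_t\,dt+dZ_t)-\avg_q\mathcal D_q\pi_q\,dt,\qquad|b_t|\le\frac{N^\ep}{N\eta_t^2},\qquad d\langle Z\rangle_t\le\frac{dt}{N\eta_t^2},
\end{equation}
where $Z$ is a martingale. Since $\int dt/(N\eta_t^2)=O(N^{-\delta})$, the integrating factor of the first term stays in $[\frac12,2]$ w.o.p.

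All the bounds in this proof hold simultaneously on an $N^{-3}$-net of values $\tilde w$. Given a bulk point, take the net point closest to $m_s(\lambda_q(s)+2i\eta_*)$. Then
\begin{equation}\label{net}
\tilde w=w+O(N^{-c}),\qquad\eta_s\in[\eta_*,3\eta_*],\qquad\eta_{t_0}\ge(s-t_0)\im\tilde w,\qquad\Phi_q(s)\le CN\eta_*M(s).
\end{equation}
For (a), let $\Phi$ be the $q'$-th column of $U(t_0,\cdot)$. Then $\mathcal D=0$, so $M(s)\le2M(t_0)\le2/(N\eta_{t_0})$.

For (b) and (c), take $\delta=\frac1{10}$. Let $v(t)=U(t_0,t)v$, let $\bar v$ be the mean of $v$ with the weights $\pi_q$ at time $t_0$, and put $M_i=\avg_q(v_q(t)-\bar v)^i\pi_q$. We have $M_0=\im\tilde w+O(N^\ep/(N\eta_t))$. Since $M_1(t_0)=0$, equation \eqref{Ito} gives $M_1=O(N^{2\ep}/(N\eta_t))$.

For $\Phi=(v-\bar v)^2$ we have $\mathcal D_q=\avg_{q'\neq q}(v_{q'}-v_q)^2/(\lambda_{q'}-\lambda_q)^2$. The inequality $\pi_q+\pi_{q'}\ge(\lambda_q-\lambda_{q'})^2\pi_q\pi_{q'}/(2\eta_t)$ then gives
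\[
\avg_q\mathcal D_q\pi_q\ge\frac{M_0M_2-M_1^2}{2\eta_t}.
\]
Inserting this in \eqref{mult}, we obtain
\[
M_2(s)\le C(\eta_s/\eta_{t_0})^{1/2}M_2(t_0)+CN^{4\ep}(N\eta_s)^{-2}.
\]
By \eqref{net},
\[
(v_q(s)-\bar v)^2\le CN^\delta(\eta_*/\eta_{t_0})^{1/2}M_2(t_0)+CN^{4\ep-\delta}.
\]
In case (b), $M_2(t_0)\le C$, and replacing $\tilde w$ by $w$ in $\bar v$ costs $O(N^{-c}(s-t_0)^{-2})$. It remains to decrease $c$. In case (c), $M_2(0)\le\avg_q(v_q-\psi(\re z_0))^2\pi_q\le C\eta_0$. Hence $\bar v=\psi(\re z_0)+O(\sqrt{\eta_0})$, where $\eta_0\le C(s+\eta_*)$.
\end{proof}

\section{Proof of Theorem~\ref{Thm_LPP}}\label{Sec_LPP}

Part (a) follows from Theorem~\ref{Thm_duality}, Proposition~\ref{Prop_density} and Lemma~\ref{Lem_local}. For part (b), let $k/N\to\kappa\in(0,1)$. The deterministic objects of Section~\ref{Sec_DBM} are continuous in $\kappa$, and we now evaluate them at the limit. We work under $\mathbb Q$ unless stated otherwise.

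\subsection{A single row}
Let $\mathsf H$ be the completion of $C_c^\infty(\HH)$ in the norm $\|\Phi\|^2=\frac1\pi\int|\nabla\Phi|^2$. If $\Phi=\int\g(w,\cdot)\nu(dw)$, then $\int\phi\,d\nu$ has variance $\|\Phi\|^2$.

Let $w,w'\in D_t$, $z=x_t(w)$ and $z'=x_t(w')$. Then
\[
\int\frac{\rho_t(dx)}{(x-z)(x-z')}=\frac{w-w'}{z-z'}=-\partial_t\log(z-z').
\]
Combine this with the same identity for $\overline{w'}$, and integrate until one of $z,z'$ becomes real. This gives
\begin{equation}\label{Green0}
\int_0^\infty\!\!\int E_t(w,x)E_t(w',x)\rho_t(dx)\,dt=\g(x_0(w),x_0(w'))=:\g_0(w,w'),
\end{equation}
which is the Green function of $D_0$. Moreover, $x_0(w)=1+\kappa-1/u-\kappa u$. So for $w,w'\in D_0$ and $x$ in the continuous part of $\rho_0$,
\begin{equation}\label{expansions}
\g=\g_0+\sum_{p\ge1}\frac{\kappa^p}p\im u^p\,\im u'^p,\qquad\log(x-x_0(w))=-\log u-\sum_{p\ge1}\frac{u^p}pe_p(x).
\end{equation}

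Let $\mathsf H_\kappa\subset\mathsf H$ consist of the functions that are harmonic on $\{\kappa|u|^2>1\}$. Let $\Psi^\kappa_p\in\mathsf H_\kappa$ be equal to $-\kappa^p\im u^p$ on $D_0$. These functions are orthogonal, with $\|\Psi^\kappa_p\|^2=p\kappa^p$. Every $\Phi\in\mathsf H_\kappa$ can be written uniquely as $\sum P_p\Psi_p^\kappa+\Phi_0$ with $\Phi_0\in H^1_0(D_0)$.

When $\Phi_0=\int\g_0(w,\cdot)\nu(dw)$, put $a(t,x)=\int E_t(w,x)\nu(dw)$. By \eqref{Green0}, the map $\Phi\mapsto((P_p),a)$ extends to an isometry $\iota$ for the squared norm
\begin{equation}\label{norm}
\sum_pp\kappa^pP_p^2+\int_0^\infty\!\!\int a^2\,d\rho_t\,dt.
\end{equation}

Let $P$ be Lipschitz and $C^1$, with coefficients $P_p$ in the basis $e_p$. Let $a$ be bounded and continuous, and zero for large $t$. Define
\[
I(P,a)=\sum_qP(\mu_q)-\E\sum_qP(\mu_q)+N^{-1/2}\sum_q\int a(t,\lambda_q)\,d\beta_q.
\]
By (W2), (W3) and the martingale central limit theorem, these variables are jointly asymptotically Gaussian, and their variances converge to \eqref{norm}.

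We say that a sequence $X_N$ \emph{has potential} $\Phi\in\mathsf H_\kappa$ if, for every $\ep>0$, some pair $(P,a)$ within $\ep$ of $\iota\Phi$ satisfies $\limsup\|X_N-I(P,a)\|_2\le\ep$. Such sequences are jointly asymptotically Gaussian, and their covariances converge to the inner products of the potentials. For example, $\xi_p(k)$ has potential $\Psi_p^\kappa$.

For $f\in C_c^\infty(t_\kappa,\infty)$, write $w_s=w(s,1-\kappa)$ and define
\[
A_f=\int f(s)\,\im w_s\,N\big(\lambda_{k+1}(s)-\E\lambda_{k+1}(s)\big)\,ds,\qquad\Phi_f=\int f(s)\,\g(w_s,\cdot)\,ds.
\]

\begin{prop}\label{Prop_row}
$A_f$ has potential $\Phi_f$. The same holds for $A_{f_N}$ if $f_N\to f$ uniformly, with supports in a fixed compact subset of $(t_\kappa,\infty)$.
\end{prop}

\begin{proof}
By the Clark--Ocone formula,
\[
A_f-\E[A_f|\mathcal F_0]=N^{-1/2}\sum_q\int\Big(\int_t^\infty f(s)K_q(t,s)\,ds\Big)d\beta_q(t),
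\]
where $K_q(t,s)=\im w_s\,\E[NU(t,s)_{k+1,q}|\mathcal F_t]$. Write $E_q=E_t(w(s,k+1),\lambda_q(t))$.

Suppose that $s-t\ge N^{-c}$. Lemma~\ref{Lem_response}(b), applied to the $\mathcal F_t$-measurable vector $v_q=\operatorname{sign}(K_q-E_q)$, gives $\E\avg_q|K_q-E_q|=O(N^{-c})$, up to the harmless factor by which $\im w_s$ differs from $\im w(s,k+1)$. Together with Lemma~\ref{Lem_response}(a) and Lemma~\ref{Lem_local}, this gives
\[
\E\avg_q(K_q-E_q)^2\le\frac{CN^{\delta-c}+o(1)}{s-t},\qquad\E\avg_qE_q^2\le\frac C{s-t}.
\]
For $s-t<N^{-c}$, Lemma~\ref{Lem_response}(a) and $\avg_qK_q\le C$ give $\E\avg_qK_q^2\le CN^\delta/(s-t)$.

Take $\delta<c$ and integrate in $s$ by Minkowski's inequality. The stochastic integral is then within $C\sqrt\ep+o(1)$ in $L^2$ of the one with the bounded integrand
\[
a^\ep(t,x)=\int_{t+\ep}^\infty f(s)E_t(w_s,x)\,ds.
\]

The derivative of $\E[A_f|\mathcal F_0]$ in $\mu_q$ is $\int f(s)K_q(0,s)\,ds$. By the same bounds and (W2), $\E[A_f|\mathcal F_0]=I(P,0)+o(1)$ in $L^2$, where $P(x)=\int f(s)\im\log(x-x_0(w_s))\,ds$. By \eqref{expansions}, $(P,a^\ep)\to\iota\Phi_f$ as $\ep\to0$. The estimates depend only on the supremum and the support of $f$, which gives the last claim.
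\end{proof}

\subsection{Conditioning on a row}
Let $\Pi$ be the orthogonal projection of $\mathsf H$ onto the closed span $\mathsf K_\kappa$ of the $\Phi_f$. We use the standard Markov decomposition of the Dirichlet space along a smooth arc (see \cite{She07}):
\begin{equation}\label{Markov}
\mathsf H=H^1_0(U_\kappa)\oplus\mathsf K_\kappa\oplus H^1_0(\{\mathsf n>\kappa\}).
\end{equation}
Fix $k_*$ with $k_*/N\to\kappa_*\in(0,\kappa)$. For a finite real sum $R=\sum c_p\xi_p(k_*)$, put $\Psi_R=\sum c_p\Psi_p^{\kappa_*}$. In the LPP model, $R$ is evaluated at the vector $\zeta$ of Theorem~\ref{Thm_duality}. It is thus a function of the last $k_*$ rows.

The next proposition says that the microscopic details of the earlier rows carry no further information about $R$.

\begin{prop}\label{Prop_Markov}
Let $\sigma=\|\Psi_R-\Pi\Psi_R\|$ and $j=N-k$. In the LPP model conditioned on $\mathcal E$,
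\[
\limsup_{N\to\infty}\Big\|e^{\sigma^2/2}\,\E[e^{iR}\,|\,B_1,\dots,B_j]-e^{iA_f}\Big\|_2\le\|\Pi\Psi_R-\Phi_f\|.
\]
\end{prop}

We need two lemmas. Put $\tilde R=\sum c_p(\kappa_*/\kappa)^p\xi_p(k)$. Its potential $\tilde\Psi$ is the projection of $\Psi_R$ onto $\mathsf H_\kappa$.

\begin{lem}\label{Lem_minor}
We have $\E[e^{iR}|\mu]=\exp(i\tilde R-\frac12\|\Psi_R-\tilde\Psi\|^2)+o(1)$ in $L^2$.
\end{lem}

\begin{proof}
The variable $\E[R^m|\mu]$ is an average over right rotations of $Y_k$, so it is a symmetric polynomial in $\mu$ of bounded degree. It is therefore the orthogonal projection of $R^m$ onto the span of a fixed finite set of monomials in the $\xi_p(k)$.

By (W3), the Gram matrix of these monomials has a nondegenerate limit. So the coefficients of the projection converge to those for the limiting Gaussian family. Now expand $e^{iR}$ in its Taylor series, bounding the remainder by the moments of $R$.
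\end{proof}

For $r\le k$, let $\mathcal G$ be generated by $\lambda(T_1)$ and by the paths $\lambda_q|_{[0,T_1]}$ with $q\ge r$. Put
\[
\mathbf d=\big(\lambda_r|_{[0,T_1]},\ (\mu_q)_{r\le q\le k},\ \lambda(T_1)\big).
\]

\begin{lem}\label{Lem_Lipschitz}
If $F(\mu)$ is real and $|\partial_qF|\le K$ for all $q$, then $\E[F|\mathcal G]$ is a $3KN$-Lipschitz function of $\mathbf d$ in the supremum norm.
\end{lem}

\begin{proof}
Given $\mathcal G$, the top $r-1$ paths are Brownian motions whose starting points have weight $\Delta(\mu)e^{-N\sum\mu_q}$. They are conditioned on their endpoints, and on avoiding each other and $\lambda_r$.

Impose the avoidance only on a finite grid of times. Every factor of the resulting density is log-supermodular, jointly in the configuration and in $\mathbf d$. So the law of $\mu$ is stochastically increasing in $\mathbf d$ \cite{KR80}. This persists as the mesh tends to $0$.

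Adding a constant to $\mathbf d$ adds the same constant to $\mu$. The claim follows on writing $F$ as the difference of the increasing functions $F+K\sum\mu_q$ and $K\sum\mu_q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Markov}]
Fix $\ep>0$. By Proposition~\ref{Prop_row}, it suffices to treat $f$ with $\|\Pi\Psi_R-\Phi_f\|<\ep$, and to obtain the bound $C_R\,\ep$. Note that $\Pi\Psi_R=\Pi\tilde\Psi$. Since $\tilde\Psi$ is harmonic on $\{\mathsf n>\kappa\}$, \eqref{Markov} gives $\Psi\in C_c^\infty(U_\kappa)$ within $\ep$ of $\tilde\Psi-\Pi\tilde\Psi$. Let $\hat\Psi$ be the projection of $\Psi$ onto $\mathsf H_\kappa$. It is also within $\ep$ of $\tilde\Psi-\Pi\tilde\Psi$.

\smallskip
\emph{Step 1: a perturbation that realises $\Psi$.}
Define $\psi(x_0(w))=\Psi(w)/\im w$ for $\tau(w)=0$, and $\psi=0$ elsewhere. Put
\[
a(t,x)=-\frac1\pi\int E_t(w,x)\,\nabla^2\Psi(w)\,d^2w.
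\]
The function $\psi$ is smooth. The change of variables $z=x_t(w)$ shows that $a$ is bounded and continuous. It vanishes for $t$ larger than some $T_0$, which we take larger than $\sup\operatorname{supp}f$. By the Poisson and Green formulas in $D_0$, together with \eqref{Green0},
\begin{equation}\label{repr}
\Psi(w)=\int\psi\,E_0(w,\cdot)\,d\rho_0+\int_0^\infty\!\!\int a(t,\cdot)E_t(w,\cdot)\,d\rho_t\,dt,\qquad w\in D_0.
\end{equation}

Move $\mu_q$ in the direction $\psi(\mu_q)/N$, and $\beta_q$ in the direction $N^{-1/2}\int_0^\cdot a(t,\lambda_q)\,dt$. Then $\lambda$ moves in the direction $v/N$, where
\[
v(s)=U(0,s)\psi(\lambda(0))+\int_0^sU(t,s)\,a(t,\lambda(t))\,dt.
\]
This vector is bounded uniformly in $N$ and $s$. Write $\partial_v$ for the corresponding derivative. Integration by parts in $\mu$ and in Wiener space gives
\begin{equation}\label{IBP}
\E[\Xi J]=\E[\partial_v\Xi]
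\end{equation}
for every bounded functional $\Xi$ of $\lambda$ that is Lipschitz in the supremum norm. Here $J=J_0+I(0,a)$, and
\[
J_0=\sum_q\psi(\mu_q)\Big(1-\frac{1-k/N}{\mu_q}\Big)-\frac1N\sum_{q,q'}\frac{\psi(\mu_q)-\psi(\mu_{q'})}{\mu_q-\mu_{q'}}.
\]

By (W1), $J_0$ is a centred smooth linear statistic up to $o(1)$ in $L^2$. By \eqref{IBP}, $\E[J_0\xi_p(k)]\to\int\psi e_p'\,d\rho_0$. By \eqref{expansions}, the first term of \eqref{repr} equals $-\sum_pp^{-1}\im u^p\int\psi e_p'\,d\rho_0$. Hence $J$ has potential $\hat\Psi$, and
\begin{equation}\label{close}
\limsup\|\tilde R-A_f-J\|_2\le2\ep.
\end{equation}

\smallskip
\emph{Step 2: the perturbation does not move the conditioning.}
By Lemmas~\ref{Lem_local} and~\ref{Lem_response} and by \eqref{repr},
\begin{equation}\label{homog}
\E\sup_{\text{bulk points}}\Big|v_q(s)-\frac{\Psi(w(s,q))}{\im w(s,q)}\Big|\to0.
\end{equation}
Here we use Lemma~\ref{Lem_response}(c) for small $s$, and the maximum principle for the part of the integral where $s-t$ is small.

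Choose $\delta>0$ with $\mathsf n\le\kappa-2\delta$ on the support of $\Psi$, and put $r=\lfloor(\kappa-\delta)N\rfloor$. By Proposition~\ref{Prop_shape}(c), we can choose $\mathcal C$ so that $(s,r)$ is a bulk point for all $s\le T_1$, and $(s,k+1)$ is one for all $s\in\operatorname{supp}f$. By \eqref{homog}, $v$ tends to $0$ uniformly on both lines. Also, w.o.p.\ $\psi(\mu_q)=0$ for all $q\ge r$.

After time $T_0$, the oscillation $\max v-\min v$ decays at rate at least $(\lambda_1-\lambda_N)^{-2}$. W.o.p.\ this rate is at least $c/(1+t)$, with an absolute constant $c$. Since $v_r(T_1)\to0$, the supremum of $|v|$ over the coordinates of $\mathbf d$ has expectation at most $C_\Psi T_1^{-c}+o(1)$.

\smallskip
\emph{Step 3: conclusion.}
Modify the test function of $\tilde R$ outside a large interval to make it Lipschitz. Let $\Theta$ be either $e^{iA_f}$ or $\E[e^{i\tilde R}|\mathcal G]$. By Step 2 and Lemma~\ref{Lem_Lipschitz}, $\limsup\E|\partial_v\Theta|\le\ep$ once $T_1$ is large.

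Put $\tilde\sigma=\|\tilde\Psi-\Pi\tilde\Psi\|$. In $L^1$ we have $\partial_vA_f\to0$ and $\partial_v\tilde R\to(\tilde\Psi,\hat\Psi)=\tilde\sigma^2+O(\ep)$. By \eqref{close} and \eqref{IBP}, the function $\chi(s)=\E[\overline\Theta\,e^{iA_f+is(\tilde R-A_f)}]$ satisfies
\[
\chi'(s)=-s\tilde\sigma^2\chi(s)+O(\ep)+o(1),\qquad0\le s\le1,
\]
with constants that depend only on $R$. Thus $\E[\overline\Theta(e^{i\tilde R}-e^{iA_f-\tilde\sigma^2/2})]=O(\ep)+o(1)$ for both choices of $\Theta$. A linear combination of the two estimates gives
\[
\big\|\E[e^{i\tilde R}|\mathcal G]-e^{iA_f-\tilde\sigma^2/2}\big\|_2^2=O(\ep)+o(1).
\]
We have $\sigma^2=\tilde\sigma^2+\|\Psi_R-\tilde\Psi\|^2$. So, by Lemma~\ref{Lem_minor}, the same estimate holds with $R$ and $\sigma$ in place of $\tilde R$ and $\tilde\sigma$. This bounds the $L^2$ norm by $C_R\sqrt\ep$, which suffices equally well because $\ep$ is arbitrary.

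By Proposition~\ref{Prop_density}, the estimate carries over to the matrix model of Theorem~\ref{Thm_duality}. There the Markov property lets us add the path after time $T_1$ to $\mathcal G$. The enlarged $\sigma$-field contains the whole path $\lambda_{k+1}$, and $A_f$ is a function of that path. So the estimate also holds conditionally on $\lambda_{k+1}$ alone.

Finally, $R$ is a function of the later rows, and $\mathcal E$ depends on $B_1,\dots,B_j$ only through $G(\cdot,j)$. Hence conditioning on $B_1,\dots,B_j$ is the same as conditioning on $G(\cdot,j)$.
\end{proof}

\subsection{Joining the rows}
We first show that the functions $\Pi\Psi_R$ are dense in $\mathsf K_\kappa$. Suppose that $\Phi\in\mathsf K_\kappa$ is orthogonal to all $\Psi_p^{\kappa_*}$. Then its sine coefficients on the semicircle $\kappa_*|u|^2=1$ vanish. Since $\Phi$ is harmonic in $U_\kappa$, it vanishes on $\{\kappa_*|u|^2>1\}$, and hence on the connected set $U_\kappa$. So its trace on $\Gamma_\kappa$ is zero, and $\Phi=0$.

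Now take rows with $\kappa_1>\dots>\kappa_m>\kappa_*$, and averages $A^1,\dots,A^m$ along them, with potentials $\Phi^1,\dots,\Phi^m$. We prove by induction on $m$ that, in the conditioned model and for every $R$,
\begin{equation}\label{induction}
\E\,e^{i(A^1+\dots+A^m+R)}\to e^{-\|\Phi^1+\dots+\Phi^m+\Psi_R\|^2/2}.
\end{equation}
The case $m=0$ follows from (W3).

Apply Proposition~\ref{Prop_Markov} at row $m$. If $S$ is a real function of the rows up to that one, then
\begin{equation}\label{swap}
\limsup\big|e^{\sigma^2/2}\,\E e^{i(S+R)}-\E e^{i(S+A_f)}\big|\le\|\Pi\Psi_R-\Phi_f\|.
\end{equation}
When $S$ is a sum of row averages, the corresponding Gaussian expressions satisfy the same inequality. This is because $\Psi_R-\Pi\Psi_R\in H^1_0(U_{\kappa_m})$ is orthogonal to $\mathsf K_{\kappa_i}$ for all $i\le m$.

First take $S=A^1+\dots+A^{m-1}$ and $A_f=A^m$, and let $\Pi\Psi_R$ approach $\Phi^m$. The induction hypothesis and \eqref{swap} give \eqref{induction} for $R=0$. Next take $S=A^1+\dots+A^m$, and let $\Phi_f$ approach $\Pi\Psi_R$. This gives \eqref{induction} for all $R$.

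By Propositions~\ref{Prop_density} and~\ref{Prop_row}, centring under $\mathbb Q$ and centring given $\mathcal E$ differ by $o(1)$. This proves Theorem~\ref{Thm_LPP}(b) for finitely many rows.

The same propositions and H\"older's inequality bound the row averages of $F$ in $L^{3/2}$, uniformly in $y$ and $N$. So the integral over $y$ differs from the mean over $m$ independent uniform rows by $O(m^{-1/3})$ in $L^{3/2}$. The same holds for the limiting field. Letting $N\to\infty$ and then $m\to\infty$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{Cor_general}}
Let $n'=nb^2$ and $T=n'/N$, so that $n'/N^2\to\infty$. Put $q(\ell)=\mathbb P(H(T)\le\ell)$. This function is log-concave. Shifting $H(T)$ by a multiple of the identity gives $q(-2T)\ge e^{-CN^2T}$. Hence $(\log q)'\le CN^2$ on $[-T-1,\infty)$. So moving the threshold in $\{L(n',N)\le-n'\}$ by $o(1/N)$ multiplies its probability by $1+o(1)$.

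Use the coupling of \cite{KMT76} in each row. For $x\ge C\log n$, outside an event of probability $Ce^{-cx}$, all partial sums up to time $n$ are within $x$ of Brownian motions. Up to a further event of the same probability, these vary by at most $x$ over unit intervals. As in \cite{BM05}, the lattice and Brownian passage times then differ by at most $CNx$.

Take $x=C'Nn'$ with $C'$ large, so that the bad event has probability $o(q(-T))$. After multiplication by $b$, the error is $O(N^2nb^3)=o(1/N)$. The two conditioning events therefore agree up to a relative error $o(1)$, and the two fields agree up to $o(1)$. \qed

\section{Proof of Theorem~\ref{Thm_Warren}}\label{Sec_Warren}

Rescale time and space by $N$, and keep only the levels $n\le CN$, for a large constant $C$. Write $\nu=n/N$ and $\mu=m/N$ for levels $n$ and $m$. We use two known results.
\begin{itemize}
\item At time $t$, the array is distributed as the spectra of the corners $H_n$ of $H(t)$. Its density on the Gelfand--Tsetlin cone depends only on the last level. Particles of the same level do not meet at positive times \cite{War07}.
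\item At a fixed time, the $\mathcal X_p$ are jointly asymptotically Gaussian, with limiting covariance $\delta_{pp'}\,p\,(\min(\mu,\nu)/\max(\mu,\nu))^{p/2}$ \cite{Bor14}. This is the covariance asserted in Theorem~\ref{Thm_Warren}.
\end{itemize}
It is therefore enough to prove the $L^2$ statement of the theorem.

Let $P_p(x;\sigma)=2\sigma^{p/2}T_p(x/2\sqrt\sigma)$ and $Q_{p-1}=P_p'/p$. The $Q_p$ are the monic orthogonal polynomials of the semicircle law of variance $\sigma$, and $Q_p$ has squared norm $\sigma^p$. Put
\[
S_p(t,n)=\sum_rP_p(X^n_r(t);\nu t).
\]

Fix $0<t_0<t'$ and $\nu'>0$. Let $F$ be $\mathcal X_p$ at time $t'$ and level $\lfloor\nu'N\rfloor$. Modify its test function outside a large interval to make it Lipschitz, and recentre. Let $Y_t$ be the conditional expectation of $F$ given the array at time $t\in[t_0,t']$.

Suppose that we change the array at time $t$ by at most $\delta$, and add drifts bounded by $b(s)$ to the driving motions. Then the array at time $s$ changes by at most $\delta+\int_t^sb$. This follows by induction on the level. Indeed, if one copy of a particle exceeds the other by more than this amount, the higher copy is not pushed up and the lower copy is not pushed down.

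It follows that $\sum_{m,r}|\partial_{m,r}Y_t|\le CN$. So the signed measure
\[
\varpi_t=\frac1N\sum_{m,r}\E\big[\partial_{m,r}Y_t\ \delta_{(m/N,\,X^m_r(t))}\big]
\]
has bounded total variation and bounded moments. We will express both $\Cov(F,S_p)$ and its time derivative in terms of $\varpi_t$.

\begin{lem}\label{Lem_Stein}
For every $p\ge1$, uniformly for $t\in[t_0,t']$ and $\nu$ bounded away from $0$,
\[
\Cov(F,S_p(t,n))=c_p(t,\nu)+o(1),\qquad c_p(t,\nu):=t\int\min(1,\nu/\mu)^p\,Q_{p-1}(x;\mu t)\,\varpi_t(d\mu,dx).
\]
\end{lem}

\begin{proof}
Let $V=Q_{p-1}(H_n;\nu t)$, padded with zeros, and let $x_r=X^n_r(t)$. Gaussian integration by parts gives
\begin{equation}\label{GUE IBP}
\frac tN\,\E[\partial_VY_t]=\E\Big[Y_t\Big(\tr H_nV-\frac tN\sum_{r,r'}\frac{Q_{p-1}(x_r)-Q_{p-1}(x_{r'})}{x_r-x_{r'}}\Big)\Big].
\end{equation}
The inner bracket is centred. Linearise the double sum around the semicircle law, and use $xQ_{p-1}-2\nu tQ_{p-2}=P_p$. This shows that the bracket equals $S_p-\E S_p+o(1)$ in $L^2$.

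The derivative of $x=X^m_r$ in the direction $V$ is $\langle e,Ve\rangle$, where $e$ is the corresponding unit eigenvector of $H_m$. If $m\le n$, condition on $H_m$. If $m>n$, condition on the spectrum of $H_m$. In either case $\langle e,Ve\rangle$ is a function of Gaussian entries or of a Haar unitary matrix. It is $O(1)$-Lipschitz in the Hilbert--Schmidt norm when the operator norms are bounded. By concentration, it is w.o.p.\ within $N^{-1/3}$ of its conditional mean, simultaneously for all $(m,r)$.

By the Wick and Weingarten formulas, that mean equals $q_\mu(x)+o(1)$ w.o.p. Here $q_\mu$ is a deterministic polynomial of degree less than $p$, with coefficients continuous in $\mu\ge0$. To identify it, apply \eqref{GUE IBP} with $S_{p'}(t,m)$ in place of $Y_t$. The fixed-time covariance gives
\[
tp'\mu\int q_\mu\,Q_{p'-1}\,d\mathrm{sc}_{\mu t}=\delta_{pp'}\,p\,(t\min(\mu,\nu))^p,
\]
where $\mathrm{sc}_\sigma$ is the semicircle law. Hence $q_\mu=\min(1,\nu/\mu)^pQ_{p-1}(\cdot\,;\mu t)$. The error is uniform in $(m,r)$ and $\sum|\partial_{m,r}Y_t|\le CN$, so the lemma follows.
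\end{proof}

Let $dK^n_r$ be the signed reflection term of $X^n_r$. The key point is that the total reflection on a level is an exact divergence.

\begin{lem}\label{Lem_reflection}
Let $g(t,x)$ be continuous in $t$ and polynomial in $x$, and write $g'=\partial_xg$. Then
\[
\E\Big[F\int_{t_0}^{t'}\sum_rg(t,X^n_r)\,dK^n_r\Big]=\int_{t_0}^{t'}\Big(\int_{\mu<\nu}g\,d\varpi_t+\frac1N\sum_{m<n}\E\Big[F\sum_rg'(t,X^m_r)\Big]\Big)dt.
\]
\end{lem}

\begin{proof}
A \emph{gap} $Z$ is the distance between two neighbouring particles on consecutive levels. It is a nonnegative semimartingale with $d\langle Z\rangle=2\,dt/N$.

For distinct gaps $Z,Z'$ and $c>0$, the density of $Z+cZ'$ vanishes at $0$. So this process has no local time at $0$, and $1_{Z=Z'=0}\,d(Z+cZ')=0$ for every $c>0$. Hence $1_{Z=Z'=0}\,dZ=0$. A particle never touches both of its barriers at once. By induction on the level, no reflection term charges the times at which two gaps vanish.

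The push associated with $Z$ is therefore half of its local time at $0$. By the occupation formula, its mean intensity is $1/N$ times the density of the array on the face $\{Z=0\}$. By the Markov property, $F$ may be replaced by $Y_t$ inside the integral.

Now apply the divergence theorem to the vector field with components $g(t,X^m_r)Y_t$ for $m<n$, and $0$ for $m\ge n$. The density does not depend on the coordinates with $m<n$. The field is tangent to every face except those between levels $n-1$ and $n$. Its flux through those faces is the required signed sum.
\end{proof}

Apply It\^o's formula to $S_p(t,n)$, with $f=P_p(\cdot\,;\nu t)$, and take the covariance with $F$. We will average over $n$ with bounded weights. The second-order term then contributes $O(1/N)$. So does the martingale term: by Gaussian integration by parts, it gives the derivative of $F$ along drifts of size $O(N^{-2})$. In this averaged sense, Lemma~\ref{Lem_reflection} gives
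\begin{equation}\label{evolution}
\begin{split}
\partial_t\Cov(F,S_p(t,n))={}&\int_{\mu<\nu}f'\,d\varpi_t+\frac1N\sum_{m<n}\Cov\Big(F,\sum_rf''(X^m_r)\Big)\\
&+\Cov\Big(F,\sum_r\partial_tf(X^n_r)\Big)+o(1).
\end{split}
\end{equation}
We evaluate the covariances by Lemma~\ref{Lem_Stein}. The levels $m\le\delta N$ contribute only $O(\delta)$.

\begin{lem}\label{Lem_algebra}
The right-hand side of \eqref{evolution} equals $p\int_{\mu<\nu}Q_{p-1}(x;\mu t)\,d\varpi_t+o(1)$.
\end{lem}

\begin{proof}
By linearity, we may replace $\varpi_t$ by a point mass at $(\mu_0,x)$. Let $\mathfrak c_\mu$ be the linear functional on polynomials that kills constants and satisfies
\[
\mathfrak c_\mu(P_p(\cdot\,;\mu t))=t\min(1,\mu/\mu_0)^pQ_{p-1}(x;\mu_0t).
\]
We must show that
\begin{equation}\label{algebra}
1_{\mu_0<\nu}f'(x)+\int_0^\nu\mathfrak c_\mu(f'')\,d\mu+\mathfrak c_\nu(\partial_tf)=p\,1_{\mu_0<\nu}\,Q_{p-1}(x;\mu_0t).
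\end{equation}

We use generating functions. For large $z$, let $g_\mu(z)$ be the small root of $z=1/g+\mu tg$, and write $g'_\mu=\partial_zg_\mu$. Then
\[
-\log(z-\cdot)=\log g_\mu+\sum_p\frac{g_\mu^p}pP_p(\cdot\,;\mu t),\qquad\partial_\mu g_\mu=-tg_\mu g_\mu',\qquad g_\mu'(\mu t-g_\mu^{-2})=1.
\]
Take $f=-\log(z-\cdot)$, with $g_\nu$ held fixed as $t$ varies. Then $f''=\partial_z^2f$ and $\partial_tf=\nu g_\nu\partial_zf$. Put
\[
R_\mu=\sum_pQ_{p-1}(x;\mu_0t)\big(\min(1,\mu/\mu_0)\,g_\mu\big)^p.
\]
Then $f'(x)=R_{\mu_0}$ and $\mathfrak c_\mu(\partial_zf)=tR_\mu g'_\mu/g_\mu$. The relations above give
\[
\mathfrak c_\mu(f'')=\partial_z\Big(\frac{tR_\mu g_\mu'}{g_\mu}\Big)=\begin{cases}-\partial_\mu(t\mu R_\mu g'_\mu),&\mu<\mu_0,\\-\partial_\mu(R_\mu g'_\mu/g_\mu^2),&\mu>\mu_0.\end{cases}
\]
Also $\mathfrak c_\nu(\partial_tf)=t\nu R_\nu g_\nu'$. So the left-hand side of \eqref{algebra} is $0$ if $\nu\le\mu_0$. If $\nu>\mu_0$, it is
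\[
R_{\mu_0}-R_{\mu_0}g'_{\mu_0}(\mu_0t-g_{\mu_0}^{-2})+R_\nu g'_\nu(\nu t-g_\nu^{-2})=R_\nu.
\]
Comparing coefficients of $g_\nu^p$ proves \eqref{algebra}.
\end{proof}

By the definition of $c_p$, the expression in Lemma~\ref{Lem_algebra} equals $(p\,c_p-\nu\partial_\nu c_p)/t$. Hence $c_p$ satisfies, weakly and up to $o(1)$, the transport equation
\[
(t\partial_t+\nu\partial_\nu)\,c_p=p\,c_p .
\]
Test it against $t^{-1}\chi(\nu/t)(\nu t)^{-p/2}$, where $\chi\in C_c^\infty(0,\infty)$. This weight is homogeneous of degree $-1-p$, and $\mathcal X_p=(\nu t)^{-p/2}(S_p-\E S_p)$. It follows that
\[
\int\chi(\alpha)\,\Cov\big(F,\mathcal X_p(tN,\lfloor\alpha tN\rfloor)\big)\,d\alpha
\]
has the same value at $t=t_0$ and at $t=t'$, up to $o(1)$.

At a fixed time, $\mathcal X_p$ is asymptotically $L^2$-continuous in the level, by the fixed-time covariance formula. Letting $\chi$ concentrate at $\nu'/t'$, we obtain
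\[
\Cov\big(F,\mathcal X_p(t_0N,\lfloor\nu't_0N/t'\rfloor)\big)\to p.
\]
Both variables have limiting variance $p$, so their difference tends to $0$ in $L^2$. This proves Theorem~\ref{Thm_Warren}. \qed

\end{document}
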